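\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newcommand{\preu}{\noindent{\sl Proof:~}}
\newcommand{\bull}{~$\diamond$\medskip}
\newcommand{\G}{\Gamma}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Pb}{{\mathbb P}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cH}{{\cal H}}

\begin{document}
\title{Random surfaces and surface subgroups\\ in variable negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In \cite{lab}, Labourie constructed random convex surfaces in compact negatively curved 3-manifolds. His model is a Markov chain indexed by the trivalent tree, which attaches to each vertex three points at infinity drawn from an equivariant family of measures. Such a chain exists for every negatively curved metric. To obtain surfaces from it, however, he needs the complex crossratio, and hence a metric of constant curvature. He asked for a construction which does without this, and about the relation between random surfaces and closed ones.

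In dimension 3 one can now always go back to a hyperbolic metric, by geometrisation and the stability theorem of Smith \cite{smi}. In higher dimension there need be no locally symmetric metric to go back to \cite{gt}, and the most basic problem is already open: does the fundamental group of a closed negatively curved manifold contain the group of a closed surface? This is the Riemannian case of Gromov's surface subgroup question.

We show that the answer is positive {\it for every pinching constant, as soon as the dimension is large enough}. In fact, if the fundamental group is hyperbolic, all we need is an inequality between the Ricci curvature and the bottom of the spectrum of the universal cover.

Our surfaces are far from totally geodesic, and no homogeneous model is involved. We take trees labelled by random walks, much as in \cite{lab}, and glue them to each other at random, with no control of the angles. In high dimension the resulting surface turns out to be transient. The Lov\'asz local lemma then allows us to replace it by a closed surface with quasiconvex fundamental group.

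Here is the plan.
\begin{itemize}
\item[\bf\ref{resu}.] {\bf Surface subgroups.} We state the main result, theorem \ref{main}, and a criterion for hyperbolic groups, theorem \ref{crit}, from which it follows.
\item[\bf\ref{brown}.] {\bf From Brownian motion to a walk.} We check the criterion for manifolds. Curvature and dimension are used only there.
\item[\bf\ref{gapsec}.] {\bf A spectral gap.} We bound the operator which describes one random gluing.
\item[\bf\ref{model}.] {\bf A combinatorial model.} We define the pieces, and show that paths which make little progress are very unlikely.
\item[\bf\ref{closing}.] {\bf Closing up.} We build a closed surface on which no such path occurs.
\item[\bf\ref{conclu}.] {\bf Conclusion.} We show that this surface is incompressible.
\end{itemize}

\section{Surface subgroups}\label{resu}

A {\it surface subgroup} is a subgroup isomorphic to the fundamental group of a closed orientable surface of genus at least 2. Gromov asked whether every one-ended hyperbolic group has one.

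\subsection{Known cases}

\begin{itemize}
\item[-] {\it Dimension 3.} Kahn and Markovi\'c \cite{km} treated closed hyperbolic 3-manifolds. By geometrisation, this covers all closed negatively curved 3-manifolds.
\item[-] {\it Locally symmetric spaces.} Their method was extended by Hamenst\"adt \cite{ham} to cocompact lattices of rank one, except for those of even dimensional real hyperbolic spaces, which were treated by Kahn and Rao \cite{kr}. Kahn, Labourie and Mozes \cite{klm} deal with many lattices of higher rank.
\item[-] {\it Combinatorial classes.} These include random groups, by Calegari and Walker \cite{cw}, and one-ended hyperbolic graphs of free groups with cyclic edge groups, by Wilton \cite{wil}.
\end{itemize}
The results in the first two items are the closest to ours. They use nearly totally geodesic pairs of pants and the mixing of a homogeneous flow, neither of which is available in variable curvature.

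\subsection{Main theorem}

\begin{theorem}\label{main}
Let $N$ be a closed connected Riemannian manifold of dimension $n$ with Gromov hyperbolic fundamental group. Suppose that ${\rm Ric}\geq-\kappa$, where $\kappa>0$, and let $\lambda$ be the bottom of the $L^2$ spectrum of the Laplacian on the universal cover. If
$$\lambda>2\kappa\sqrt n,$$
then $\pi_1(N)$ contains a quasiconvex surface subgroup. This subgroup can be chosen to surject onto any given finite quotient of $\pi_1(N)$.
\end{theorem}

If the sectional curvature is at most $-1$, then $\pi_1(N)$ is hyperbolic and $\lambda\geq(n-1)^2/4$ by McKean's theorem \cite{mck}. If it is also at least $-b^2$, we may take $\kappa=(n-1)b^2$. Since $(n-1)^2>n(n-2)$, we obtain:

\begin{coro}\label{pinch}
Let $b\geq1$ and $n\geq64b^4+2$. The fundamental group of every closed $n$-manifold with sectional curvature in $[-b^2,-1]$ contains a quasiconvex surface subgroup.
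\end{coro}

This applies for instance to all closed manifolds of $1/4$-pinched negative curvature in dimension at least $1026$. More generally, when the sectional curvature is at most $-1$, it suffices that ${\rm Ric}>-(n-1)^2/(8\sqrt n)$. The assertion about finite quotients is the counterpart of a theorem of Lafont, Rao and Sun \cite{lrs} on Kleinian groups.

\subsection{A criterion for hyperbolic groups}\label{walks}

A {\it walk} for a group $\G$ consists of
\begin{itemize}
\item[$(a)$] a set $X$ with a free action of $\G$, such that $\bar X=X/\G$ is finite;
\item[$(b)$] an irreducible $\G$-invariant Markov kernel $Q$ on $X$, such that each $Q(x,\cdot)$ has finite support and $Q(x,x)\geq1/2$;
\item[$(c)$] a positive $\G$-invariant function $m$ on $X$, of total mass 1 on $\bar X$, such that $m(x)Q(x,y)=m(y)Q(y,x)$.
\end{itemize}
We join $x$ to $y$ when $Q(x,y)>0$. This graph, with its distance $d$, is quasi-isometric to $\G$. Let $\rho$ be the norm of $Q$ on $\ell^2(X,m)$. Let $(\nu_x)_{x\in X}$ be the harmonic measures on the Poisson boundary. They are pairwise equivalent, and $\nu_x=\sum_yQ(x,y)\nu_y$. The {\it correlation} of the walk is
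$$
\chi=\max_{x}\Big\Vert\sum_yQ(x,y)\,\frac{d\nu_y}{d\nu_x}\otimes\frac{d\nu_y}{d\nu_x}-1\Big\Vert_{L^2(\nu_x\otimes\nu_x)}.
$$
It measures the dependence between the limit points of two trajectories which share their first step and are independent afterwards.

\begin{theorem}\label{crit}
If a hyperbolic group $\G$ has a walk with $\chi<1-\rho$, then it contains a quasiconvex surface subgroup, which can be chosen to surject onto any given finite quotient of $\G$.
\end{theorem}

\subsection{Strategy of proof}

This paragraph is only heuristic. A piece is a thickened trivalent graph, each edge of which is mapped to the displacement of a walk of $t$ steps. Its boundary curves look like long trajectories of the walk. We glue pieces along equal trajectories, with a random shift.

Consider a point on one of these curves. In the next piece, exactly one other boundary curve runs along the edge facing that point, and so on indefinitely. The process of returns to a given place is therefore critical, to first order in $1/t$. The next term is a difference of two squares: one measures the dependence of an observable on a single point of the trajectory, the other its joint dependence on the past and the future. The inequality $\chi<1-\rho$ gives this difference the right sign. It holds in high dimension because two random directions are almost orthogonal.

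The expected number of returns then decays exponentially. In a hyperbolic group it is enough to exclude returns within a bounded range of lengths, and the local lemma does so.

Several ingredients are borrowed. The labelled trivalent tree comes from \cite{lab}. The matching of a family of pieces with its mirror image comes from \cite{km}, and thickened graphs are used in \cite{cw}. Passing from a random process on a tree to a finite object is an idea of Bowen \cite{bow}. The probabilistic tools are credited where they appear.

\subsection{Comments and questions}

\subsubsection{The range of the theorem}
By Cheng's inequality \cite{che}, $\lambda\leq(n-1)\kappa/4$, with equality in constant curvature. Our hypothesis thus asks that $\lambda$ be a fraction, about $8/\sqrt n$, of its largest possible value. It also forces $n\geq66$. So we prove nothing new in low dimension, and Gromov's question remains open for negatively curved manifolds in general.

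\subsubsection{Removing the pinching}
Theorem \ref{crit} leaves the choice of the walk free, and we only use approximations of Brownian motion. Is there an $n_0$ such that the group of every closed negatively curved manifold of dimension at least $n_0$ has a walk with $\chi<1-\rho$?

\section{From Brownian motion to a walk}\label{brown}

Let $N$ be as in theorem \ref{main}, let $M$ be its universal cover and $\G=\pi_1(N)$. Let $P_s=e^{s\Delta}$ be the heat semigroup of $M$. Its norm on $L^2(M)$ is $e^{-\lambda s}$. Its kernel satisfies $p_s(x,y)\leq Cs^{-n/2}e^{-d(x,y)^2/5s}$ for $s\leq1$ \cite{ly}, and the volume of balls grows at most exponentially.

\subsection{Random harmonic functions}

\begin{lemma}\label{harm}
Let $x\in M$ and $0<\tau\leq1$. Let $h$ be a random positive continuous function on $M$ such that $P_\tau h=h$, $h(x)=1$, and $\E h(y)=1$ for all $y$. Let $h'$ be an independent copy of $h$. Then
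$$\big(\E\,(P_\tau(hh')(x)-1)^2\big)^{1/2}\leq2\tau\kappa\sqrt n+C\tau^{3/2},$$
where $C$ depends only on $N$.
\end{lemma}

\preu We first recall the reverse Poincar\'e inequality of Bakry and Ledoux (see \cite{bgl}). Let $f$ be smooth, bounded, with bounded derivatives, and let $\Phi(s)=P_s|\nabla P_{T-s}f|^2$. Bochner's formula and Jensen's inequality give $\Phi'\geq-2\kappa\Phi+\frac2n(\Delta P_Tf)^2$. Since $P_Tf^2-(P_Tf)^2=2\int_0^T\Phi$, we get
\begin{equation}\label{bl}
P_Tf^2\geq\frac{1-e^{-2\kappa T}}{\kappa}|\nabla P_Tf|^2+\frac{2}{n\kappa}\Big(T-\frac1{2\kappa}\Big)(\Delta P_Tf)^2.
\end{equation}
Let $g$ be a bounded random variable and $f(y)=\E(gh(y))$. Then $f$ is bounded and $P_\tau f=f$, so $f$ is smooth with bounded derivatives. Moreover $f(y)^2\leq\E(g^2h(y))$, hence $P_Tf^2(x)\leq\E g^2$ when $T$ is a multiple of $\tau$. Letting such a $T$ go to infinity in (\ref{bl}), we find
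$$\Delta f=0,\qquad|\nabla f(x)|^2\leq\kappa\,\E g^2.$$
Since $g$ is arbitrary, $h$ is almost surely harmonic in the sense of distributions, hence harmonic. By the Cheng--Yau estimate \cite{cy}, $|\nabla\log h|\leq C$. We may therefore take $g=\langle\nabla h(x),e\rangle$ for a unit vector $e$. Then $\langle\nabla f(x),e\rangle=\E g^2$, so $\E g^2\leq\kappa$. The $n$ eigenvalues of the matrix $\E(\nabla h(x)\otimes\nabla h(x))$ thus lie in $[0,\kappa]$. The sum of their squares is
$$\E\langle\nabla h(x),\nabla h'(x)\rangle^2\leq n\kappa^2.$$

Finally, let $v=\langle\nabla h,\nabla h'\rangle$. The Cheng--Yau estimate and interior elliptic estimates give $|v(y)-v(x)|\leq Cd(x,y)e^{Cd(x,y)}$. As $\Delta(hh')=2v$,
$$P_\tau(hh')(x)-1=2\int_0^\tau P_sv(x)\,ds=2\tau v(x)+O(\tau^{3/2}),$$
uniformly in $h$, $h'$ and $x$.\bull

\subsection{Discretisation}

\begin{proposition}\label{disc}
If $\lambda>2\kappa\sqrt n$, then $\G$ has a walk with $\chi<1-\rho$.
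\end{proposition}

\preu Fix $\tau$ so small that the bound of lemma \ref{harm} is less than $1-e^{-\lambda\tau}$. For $j$ large, partition $N$ into finitely many Borel sets of positive volume and diameter at most $1/j$. Let $X_j$ be the set of their lifts to $M$, and let $m$ be proportional to the volume. Start from the Markov kernel
$$(x,y)\mapsto\frac1{{\rm vol}(x)}\int_{x\times y}p_\tau,$$
whose norm is at most $e^{-\lambda\tau}$. Delete the transitions between cells at distance more than $j$, and put their mass on the diagonal. We obtain an irreducible reversible kernel $Q_j$ of finite range, with norm at most $e^{-\lambda\tau}+o(1)$. Passing to $(1+Q_j)/2$ preserves the harmonic measures, and halves both the correlation and the distance from the norm to 1. So it is enough to show that, along a subsequence, the correlation $\chi_j$ of $Q_j$ has a limit which satisfies the bound of lemma \ref{harm}.

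Let $x_j$ be a cell at which $\chi_j$ is attained. We may assume that these cells converge to a point $x$ of $M$. Put $h_j(y)=\frac{d\nu_y}{d\nu_{x_j}}(\xi)$, where $\xi$ has law $\nu_{x_j}$. This is a random positive $Q_j$-harmonic function, with $h_j(x_j)=1$ and $\E h_j(y)=1$. If $h_j'$ is an independent copy, then
\begin{equation}\label{chij}
\chi_j^2=\E\big(Q_j(h_jh_j')(x_j)-1\big)^2.
\end{equation}

View $h_j$ as a function on $M$. In what follows the constants may depend on $\tau$, but not on $j$ or $\xi$. Since $p_\tau$ is positive, $h_j(z)\geq c\int_{B(z,3)}h_j$. Hence $I(z)=\int_{B(z,1)}h_j$ satisfies $I(z)\geq c'I(z')$ whenever $d(z,z')\leq1$, and $I(z)\leq Ce^{Cd(x,z)}$. We insert this in the equation $h_j=Q_jh_j$ and use the Gaussian bound. As the added diagonal mass tends to 0, we get
$$h_j(z)\leq Ce^{Cd(x,z)}.$$
It follows that the functions $P_\tau h_j$ lie in a fixed compact subset of $C^0(M)$, and that $h_j-P_\tau h_j$ tends to 0 on compact sets, uniformly in $\xi$. Along a subsequence, $P_\tau h_j$ converges in law to a random function $h$. By dominated convergence, $h$ satisfies the hypotheses of lemma \ref{harm}, and (\ref{chij}) converges to $\E(P_\tau(hh')(x)-1)^2$.\bull

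\section{A spectral gap}\label{gapsec}

From now on we fix a walk with $\chi<1-\rho$. The letters $C$ and $c$ denote positive constants which depend only on the walk.

\subsection{The shift operators}

We give the space of trajectories $(\omega_s)_{s\in\Z}$ in $X$ the stationary Markov measure for which $\omega_0$ has distribution $m$. This measure is infinite. For an interval $I$ of $\Z$, let $E_I$ be the orthogonal projection of $L^2$ onto the functions of $(\omega_s)_{s\in I}$, and write $E_s=E_{\{s\}}$. By the Markov property,
\begin{itemize}
\item[-] if $I$ and $J$ meet, then $E_IE_J=E_{I\cap J}$;
\item[-] if $a=\max I\leq b=\min J$, then $E_IE_J=E_aE_b$, and this operator has norm at most $\rho^{b-a}$.
\end{itemize}
The second property and Schur's test show that for every $Y\in L^2$,
\begin{equation}\label{bessel}
\sum_s\Vert E_sY\Vert^2\leq\sum_s\Vert E_{[s-1,s]}Y\Vert^2\leq C\Vert Y\Vert^2.
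\end{equation}

For an integer $t\geq1$, let $\cH$ be the $\ell^2$ space of $X\times X$ for the measure $m(x)Q^t(x,y)$. Define operators $S_s$ on $\cH$ by
$$S_s\phi(x,y)=\E\big(\phi(\omega_s,\omega_{s+t})\mid\omega_0=x,\ \omega_t=y\big).$$
Then $S_s^*=S_{-s}$ and $\Vert S_s\Vert\leq\min(1,\rho^{|s|-t})$. This section is devoted to the following estimate.

\begin{proposition}\label{gap}
There is $c>0$ such that $\Vert\sum_{s\in\Z}S_s\Vert\leq t-c$ for all large $t$.
\end{proposition}

\subsection{A general inequality}

Let $Y\in L^2$ be a function of $\omega_0,\ldots,\omega_r$, with $r\geq1$, and let $Y^{(s)}$ be the same function of $\omega_s,\ldots,\omega_{s+r}$. Put
$$\cA(Y)=\sum_{s\in\Z}\langle Y,Y^{(s)}\rangle=\lim_{k\to\infty}\frac1k\Vert Y^{(1)}+\cdots+Y^{(k)}\Vert^2.$$
The second expression shows that $\sqrt{\cA}$ is a shift invariant seminorm. For $0<s<r$, let
$$W_sY=Y-E_{[0,s]}Y-E_{[s,r]}Y+E_sY.$$
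Given $\omega_s$, the past and the future are independent, and $W_sY$ is the mixed term in the corresponding Hoeffding decomposition.

\begin{lemma}\label{general}
We have
$$\cA(Y)\leq r\Vert Y\Vert^2+\sum_{0<s<r}\big(\Vert E_sY\Vert^2-\Vert W_sY\Vert^2\big)+\frac{\Vert E_0Y\Vert^2+\Vert E_rY\Vert^2}{1-\rho}.$$
In particular $\cA(Y)\leq(r+C)\Vert Y\Vert^2$.
\end{lemma}

\preu For $0<s<r$,
$$2\langle Y,Y^{(s)}\rangle=2\langle E_{[s,r]}Y,E_{[s,r]}Y^{(s)}\rangle\leq\Vert E_{[s,r]}Y\Vert^2+\Vert E_{[0,r-s]}Y\Vert^2.$$
We sum over these $s$, change $s$ into $r-s$ in the last term, and use
$$\Vert E_{[0,s]}Y\Vert^2+\Vert E_{[s,r]}Y\Vert^2=\Vert Y\Vert^2+\Vert E_sY\Vert^2-\Vert W_sY\Vert^2.$$
For $s\geq r$, we have $\langle Y,Y^{(s)}\rangle\leq\rho^{s-r}\Vert E_rY\Vert\,\Vert E_0Y\Vert$. This proves the first inequality. The second follows by (\ref{bessel}).\bull

\subsection{Proof of proposition \ref{gap}}

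The operator $\sum S_s$ is self-adjoint with a nonnegative kernel. So it suffices to prove $\cA(Z)\leq t-c$ when $Z=\phi(\omega_0,\omega_t)$, $\phi\geq0$ and $\Vert Z\Vert=1$. Let $L$ be a large integer, to be chosen independently of $t>2L$. The constants below do not depend on $L$. Put
$$U^2=\sum_{s=L}^{t-L}\Vert E_sZ\Vert^2,\qquad W^2=\sum_{s=L}^{t-L}\Vert W_sZ\Vert^2,$$
$$\beta=\Vert E_{[0,L]}Z\Vert^2+\Vert E_{[t-L,t]}Z\Vert^2.$$

\medskip\noindent
{\bf Step 1:} {\em there are $\theta<1$ and $\epsilon_L\to0$, depending only on the walk, such that $U\leq\theta W+C\epsilon_L$ for $L$ large.}

\medskip
Let $H_{a,b}(x)=\sum_{y,z}Q^a(x,y)Q^b(x,z)\phi(y,z)$. For $L\leq s\leq t-L$, put $u_s=H_{s,t-s}$ and $u_s'=H_{s-1,t-s-1}$. Thus $E_sZ=u_s(\omega_s)$.

Fix $x$. For $Q(x,y)>0$, let $k_y^a(z)=Q^{a-1}(y,z)/Q^a(x,z)$. On the event $\omega_s=x$, consider
$$\Theta=\sum_yQ(x,y)\big(k_y^s(\omega_0)-1\big)\big(k_y^{t-s}(\omega_t)-1\big).$$
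Its conditional expectation given the past of $s$ vanishes, and so does the one given the future. Since $\sum_yQ(x,y)k_y^a=1$, we obtain
\begin{equation}\label{key}
Qu_s'(x)-u_s(x)=\E(Z\Theta\mid\omega_s=x)=\E\big((W_sZ)\Theta\mid\omega_s=x\big).
\end{equation}
Furthermore
$$\E(\Theta^2\mid\omega_s=x)=\sum_{y,y'}Q(x,y)Q(x,y')\,c_s(y,y')\,c_{t-s}(y,y'),$$
where $c_a(y,y')$ is the covariance of $k_y^a(\omega_a)$ and $k_{y'}^a(\omega_a)$ for the walk started at $x$. Now $Q(x,y)k_y^a(\omega_a)$ is the probability that $\omega_1=y$ given $\omega_a,\omega_{a+1},\ldots$ It is a bounded reverse martingale. Since $Q(x,x)\geq1/2$, the tail $\sigma$-algebra coincides with that of the Poisson boundary, by the zero-two law \cite{der}. Hence $k_y^a(\omega_a)$ converges to $d\nu_y/d\nu_x$. As $s$ and $t-s$ go to infinity, the last sum therefore has a limit which is at most $\chi^2$. Choose $\theta<1$ with $\chi<\theta(1-\rho)$. For $L$ large, (\ref{key}) gives $\Vert Qu_s'-u_s\Vert\leq\theta(1-\rho)\Vert W_sZ\Vert$, and so
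\begin{equation}\label{key2}
(1-\rho)\Vert u_s\Vert\leq\Vert Qu_s-u_s\Vert\leq\theta(1-\rho)\Vert W_sZ\Vert+\Vert u_s'-u_s\Vert.
\end{equation}

It remains to bound the last term. Let $\epsilon_L^2=\max_y\sum_z|Q^{L-1}(y,z)-Q^L(y,z)|$. Since $Q$ is the average of the identity and of a Markov kernel, $\epsilon_L^2$ is at most the $\ell^1$ distance between the binomial laws of parameters $(L-1,\frac12)$ and $(L,\frac12)$. So $\epsilon_L\to0$. Also $0\leq Q^{L-1}\leq2Q^L$ entrywise, so that $|Q^{L-1}-Q^L|\leq Q^L$. By the Cauchy--Schwarz inequality, the functions
\begin{eqnarray*}
Z'&=&\sum_z(Q^{L-1}-Q^L)(\omega_{t-L},z)\,\phi(\omega_0,z),\\
Z''&=&\sum_z(Q^{L-1}-Q^L)(\omega_L,z)\,\phi(z,\omega_t)
\end{eqnarray*}
have norm at most $\epsilon_L$. On the event $\omega_{s-1}=\omega_s=x$, whose measure is at least $m(x)/2$, the value of $E_{[s-1,s]}Z'$ is $u_s'(x)-H_{s-1,t-s}(x)$. On the event $\omega_s=x$, the value of $E_sZ''$ is $H_{s-1,t-s}(x)-u_s(x)$. By (\ref{bessel}), $\sum_s\Vert u_s'-u_s\Vert^2\leq C\epsilon_L^2$. Step 1 now follows from (\ref{key2}).

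\medskip\noindent
{\bf Step 2:} {\em we have $1\leq2\beta+C(U^2+W^2)$.}

\medskip
Consider the orthogonal decomposition
$$Z=E_{[0,L]}Z+\sum_{s=L}^{t-L-1}\big(E_{[0,s+1]}Z-E_{[0,s]}Z\big)+\big(Z-E_{[0,t-L]}Z\big).$$
The term of index $s$ equals $E_{[0,s+1]}W_sZ+(E_{[s,s+1]}Z-E_sZ)$. Since $Z\geq0$ and the nonzero entries of $Q$ are bounded below, we have $0\leq E_{[s,s+1]}Z\leq CE_sZ$. This term therefore has norm at most $\Vert W_sZ\Vert+C\Vert E_sZ\Vert$. The last term equals $W_{t-L}Z+(E_{[t-L,t]}Z-E_{t-L}Z)$, and has norm at most $\Vert W_{t-L}Z\Vert+\Vert E_{[t-L,t]}Z\Vert$. We add the squares.

\medskip\noindent
{\bf Final step.} By steps 1 and 2, if $\beta\leq1/4$ and $L$ is large, then $W$ is bounded below by a positive constant. Using step 1 again, we can fix $L$ and $c>0$ so that $\beta\leq1/4$ implies $W^2-U^2\geq2c$. In lemma \ref{general}, the indices $s<L$ and $s>t-L$ contribute at most $C\beta$, by (\ref{bessel}) applied to $E_{[0,L]}Z$ and $E_{[t-L,t]}Z$. So there is $\beta_0>0$ such that $\beta\leq\beta_0$ implies
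$$\cA(Z)\leq t+U^2-W^2+C\beta\leq t-c.$$
If $\beta>\beta_0$, then one of $E_{[0,L]}Z$ and $E_{[t-L,t]}Z$, call it $Y$, satisfies $\Vert Z-Y\Vert^2\leq1-\beta_0/2$. In this case
$$\sqrt{\cA(Z)}\leq\sqrt{\cA(Y)}+\sqrt{\cA(Z-Y)}\leq\sqrt{L+C}+\sqrt{(t+C)(1-\beta_0/2)},$$
which is less than $\sqrt{t-c}$ for $t$ large.\bull

\section{A combinatorial model}\label{model}

From now on $t$ is a large integer, and
$$K=t^6,\qquad q=K^7.$$
We write $A\lesssim B$ if $A\leq(1+e^{-\alpha t})B$ for $t$ large, where $\alpha>0$ is independent of $t$. We write $A\approx B$ if also $B\lesssim A$. A number of such relations which is polynomial in $t$ may be multiplied together. The chain $\bar Q$ induced on $\bar X$ is finite, irreducible and aperiodic, so $\bar Q^r(\bar x,\bar y)\approx m(\bar y)$ for all $r\geq t$.

\subsection{Pieces}

\subsubsection{Arrows and words}
An {\it arrow} from $\bar x$ to $\bar y$ is the $\G$-orbit $g$ of a pair $(x,y)$ above $(\bar x,\bar y)$. We put $|g|=d(x,y)$ and $Q^r(g)=Q^r(x,y)$. Since the action is free, the arrows form a groupoid.

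A {\it word} is a cyclic sequence $w=(w_i)_{i\in\Z/qt}$ of arrows, its {\it letters}, where $w_i$ goes from a point $w(i)$ of $\bar X$ to $w(i+1)$, and $Q(w):=\prod_iQ(w_i)>0$. If $0\leq r\leq qt-t$ and we prescribe $w(p)$ and the letters $w_p,\ldots,w_{p+r-1}$, then the sum of $Q(w)$ over the other letters is
\begin{equation}\label{window}
\approx m(w(p))\,Q(w_p)\cdots Q(w_{p+r-1}).
\end{equation}
In other words, such a portion of a word looks like a stationary trajectory.

\subsubsection{Labellings}
Tile the hyperbolic plane by regular $q$-gons with angles $2\pi/3$. Let $\Sigma$ be a closed oriented surface which is a quotient of this tiling. By residual finiteness, we can choose it so that the union of the tiles within $3q$ edges of any given tile lifts isomorphically to the plane. Let $f$ be the number of tiles of $\Sigma$.

A {\it labelling} of $\Sigma$ assigns
\begin{itemize}
\item[-] to each vertex, a point of $\bar X$;
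\item[-] to each oriented edge, an arrow between the labels of its ends, with inverse arrows for opposite orientations;
\item[-] to each tile $F$, with vertices $(v_i)_{i\in\Z/q}$ in cyclic order, a word and {\it positions} $p(F,v_i)\in\Z/qt$, where $p(F,v_{i+1})=p(F,v_i)+t$.
\end{itemize}
We require the label of the edge $v_iv_{i+1}$ to be the product of the $t$ letters starting at $p(F,v_i)$. Thus the two sides of an edge carry two paths of $t$ steps with the same ends. There are finitely many labellings.

\subsubsection{The random labelling}
We define a probability measure $\pi$ on labellings in three stages. The vertices are labelled independently with law $m$. Next, independently for each edge, the arrow $g$ from $\bar x$ to $\bar y$ is chosen with probability $Q^t(g)/\bar Q^t(\bar x,\bar y)$; by reversibility the orientation does not matter. Last, independently for each tile, $p(F,v_0)$ is chosen uniformly, and the letters facing each edge are those of a walk of $t$ steps conditioned on its product.

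The following properties are immediate.
\begin{itemize}
\item[$(i)$] The labels of disjoint closed subcomplexes are independent.
\item[$(ii)$] The labels of two adjacent tiles are independent given the label of their common edge.
\item[$(iii)$] An edge has a given possible label $g$, starting at $\bar x$, with probability $\approx m(\bar x)Q^t(g)\geq e^{-Ct}$.
\item[$(iv)$] A tile has a given word $w$ and given positions with probability $\approx Q(w)/qt$.
\end{itemize}

\subsection{Passages and patterns}

\subsubsection{Passages}
A {\it passage} is a way to go from an {\it entry tile} $A$ to an {\it exit tile} $B$.
\begin{itemize}
\item[-] A passage of {\it type $0$} is a tile $A$ together with one of its vertices $v$. The exit tile $B$ is the other tile containing the edge of $\partial A$ which starts at $v$. We put $v'=v$.
\item[-] A passage of {\it type $j$}, for $1\leq j\leq K^6$, is a path of $j$ edges without backtracking, from a vertex $v$ to a vertex $v'$. Here $A$ is the tile at $v$ which does not contain the first edge, and $B$ is the tile at $v'$ which does not contain the last edge.
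\end{itemize}
Given $A$ and $v$, there are $n_j$ passages of type $j$, where $n_0=1$ and $n_j=2^{j-1}$ for $j\geq1$.

For $j\geq1$ the path is embedded, it meets $A$ only at $v$ and $B$ only at $v'$, and $A$ and $B$ are disjoint. Indeed, by the Gauss--Bonnet formula, a disk in the plane which is a union of tiles has at least $q$ convex corners. A path of at most $j$ edges which closed up, or which left a tile or a union of two adjacent tiles and came back to it, would cut off such a disk with at most $j+3$ convex corners.

\subsubsection{Readings}
In a labelling, the {\it reading} of a passage is
$$r=(j;\ w,p;\ g_1,\ldots,g_j;\ w',p').$$
Here $w$ and $w'$ are the words of $A$ and $B$, $p=p(A,v)$, $p'=p(B,v')$, and the $g_i$ are the labels of the edges of the path. If $j=0$, the arrow $g=w_p\cdots w_{p+t-1}$ is the inverse of $w'_{p'-t}\cdots w'_{p'-1}$. Put
$$
J(r)=\frac{n_j}{qt^2}\,\frac{Q(w)Q(w')}{m(w'(p'))}\times
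\begin{cases}1/Q^t(g)&\hbox{if }j=0,\\ Q^t(g_1)\cdots Q^t(g_j)&\hbox{if }j\geq1.\end{cases}
$$
From the definition of $\pi$ and properties $(i)$ to $(iv)$, for a given tile and a given passage of type $j$,
\begin{equation}\label{marg}
\pi(\hbox{the word is }w)\approx Q(w),\qquad\pi(\hbox{the reading is }r)\approx\frac{J(r)}{qn_j}.
\end{equation}

\subsubsection{Patterns}
A {\it pattern} records a path which crosses $k\geq0$ pieces. It consists of words $w^0,\ldots,w^k$, readings $r_1,\ldots,r_k$, where $r_i$ goes from $w^{i-1}$ to $w^i$, and integers $s_0,\ldots,s_k$. We require that
$$p(r_{i+1})=p'(r_i)+s_i\pmod{qt}\qquad\hbox{for }0<i<k.$$
If $k=0$, it also includes a starting position on $w^0$.

We follow $w^0$ for $s_0$ letters (backwards if $s_0<0$) so as to arrive at $p(r_1)$, then the edges of $r_1$, then $w^1$ for $s_1$ letters from $p'(r_1)$, and so on. The product of all the arrows met is the {\it displacement} of the pattern. If $j_i$ is the type of $r_i$, the {\it length} and the {\it weight} of the pattern are
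$$\ell=\sum_{i=0}^k|s_i|+\sum_{i=1}^k\max(1,j_i),\qquad{\rm wt}=Q(w^0)\prod_{i=1}^k\frac{J(r_i)}{Q(w^{i-1})}.$$
A pattern is {\it bad} if $K\leq\ell\leq K^6$ and its displacement $g$ satisfies $|g|<\ell/K$.

\subsection{Bad patterns are rare}

\begin{proposition}\label{rare}
For $t$ large, the sum of $256^{j_1+\cdots+j_k}\,{\rm wt}$ over all bad patterns is at most $e^{-t^3/2}$.
\end{proposition}

\preu Fix $h$ so large that $x\mapsto e^{-hd(o,x)}$ is in $\ell^2(X,m)$ for every $o$, and put $\eta=2/t^3$. For a bad pattern,
\begin{equation}\label{cheb}
1\leq e^{(\ell-K)/t^3}e^{h(\ell/K-|g|)}\leq e^{-t^3}e^{\eta\ell}e^{-h|g|}.
\end{equation}

Fix the numbers $s_0,j_1,s_1,\ldots,j_k,s_k$, with $\ell\leq K^6$, and let us sum $e^{-h|g|}\,{\rm wt}$ over the corresponding patterns. We rotate each word so that the pattern enters it at position 0. This gives a factor $qt$ for each of the $k+1$ words. The only letters of $w^i$ which play a role lie between $\min(-t,s_i)$ and $\max(0,s_i+t)$, and we sum over the others by (\ref{window}). The result is
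$$\lesssim qt\,\prod_{i=1}^k\frac{n_{j_i}}t\ \E\,e^{-hd(\omega^0_0,\,\omega^k_{s_k})},$$
where $\omega^0,\ldots,\omega^k$ are the following random trajectories. The first is a two-sided trajectory of the walk, with $\omega^0_0$ of law $m$ in a fundamental domain. If $j_{i+1}=0$, then $\omega^{i+1}$ is a new trajectory, conditioned on
$$(\omega^{i+1}_{-t},\omega^{i+1}_0)=(\omega^i_{s_i+t},\omega^i_{s_i}).$$
If $j_{i+1}\geq1$, we run the walk for $tj_{i+1}$ steps from $\omega^i_{s_i}$, and $\omega^{i+1}$ is a new trajectory which is at the point reached at time 0.

The transition from $(\omega^i_{-t},\omega^i_0)$ to $(\omega^i_{s},\omega^i_{s+t})$ is given by the operator $S_{s+t}$ on $\cH$. The transition from the latter pair to $(\omega^{i+1}_{-t},\omega^{i+1}_0)$ is given by one of the operators
$$R_0\phi(x,y)=\phi(y,x),\qquad R_j\phi(x,y)=\sum_{x',y'}Q^{tj}(x,x')Q^t(x',y')\phi(y',x').$$
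They satisfy $\Vert R_j\Vert\leq\rho^{tj}$ for all $j\geq0$. The expectation above is therefore
$$\sum_o\big\langle\phi_o,\ S_{s_0+t}R_{j_1}S_{s_1+t}\cdots R_{j_k}S_{s_k+t}\,\psi_o\big\rangle,$$
where $o$ runs over the fundamental domain, $\phi_o$ is the indicator function of $\{y=o\}$, and $\psi_o(x,y)=e^{-hd(o,x)}$. The norms of $\phi_o$ and $\psi_o$ do not depend on $t$.

All these terms are nonnegative, so we may now sum over all values of the $s_i$ and $j_i$. Put
$${\bf S}=\sum_{s\in\Z}e^{\eta|s|}S_{s+t},\qquad{\bf R}=\sum_{j\geq0}256^jn_je^{\eta\max(1,j)}R_j.$$
Then $\Vert{\bf R}\Vert\leq1+O(t^{-3})$, and by proposition \ref{gap},
$$\Vert{\bf S}\Vert\leq t-c+\sum_s(e^{\eta|s|}-1)\min(1,\rho^{|s+t|-t})=t-c+O(1/t).$$
Thus $\Vert{\bf S}\Vert\,\Vert{\bf R}\Vert/t\leq1-c/2t$ for $t$ large. By (\ref{cheb}), the sum in the proposition is at most
$$Cqt\,e^{-t^3}\,\Vert{\bf S}\Vert\sum_{k\geq0}\Big(1-\frac c{2t}\Big)^k\leq Cqt^3e^{-t^3},$$
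and $q$ is a power of $t$.\bull

\section{Closing up}\label{closing}

\subsection{The local lemma}

We shall use the Lov\'asz local lemma twice, in the following form, due to Erd\H os and Spencer \cite{es}.

\begin{lemma}\label{lll}
Consider a finite family of events, with a symmetric relation of neighbourhood for which every event is its own neighbour. Suppose that for each event $B$,
\begin{itemize}
\item[-] the probabilities of the neighbours of $B$ add up to at most $1/4$;
\item[-] the probability of $B$ does not increase when we condition on the failure of any set of events which are not neighbours of $B$.
\end{itemize}
Then with positive probability all the events fail. Moreover, conditioning on the failure of any set of them at most doubles the probability of each $B$.
\end{lemma}

This is the usual asymmetric statement, with the numbers $x_B=2\Pb(B)$.

\subsection{Admissible labellings}

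Proposition \ref{rare} is an estimate on average. We need an estimate for each piece that we use. So we must discard some labellings, while keeping (\ref{marg}) essentially true. We do this by forbidding large conditional probabilities, as in \cite{beck}, and by using the local lemma to control the conditioned measure, as in \cite{hss}.

The {\it danger} $D(r)$ of a reading is the sum of the weights of the bad patterns containing $r$, counted once for each occurrence, divided by $J(r)$. The danger $D(w)$ of a word is the number of bad patterns with $k=0$ and $w^0=w$.

A {\it block} is a passage or a tile of $\Sigma$; a tile is given the type 0. The {\it support} of a block is the closed subcomplex formed by its tiles and its path. It has at most $3q$ vertices. In a labelling, the danger of a block is that of its reading or word. Put
$$\delta_j=4^{-j}e^{-t^2},$$
and write $\delta(\sigma)=\delta_j$ for a block $\sigma$ of type $j$. A vertex $v$ lies in the support of at most $10q2^j$ blocks of type $j$. Hence
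\begin{equation}\label{local}
\sum_{\sigma\ni v}\delta(\sigma)\leq20qe^{-t^2}.
\end{equation}

\begin{proposition}\label{admis}
For $t$ large, there are a set of {\em good} words and a probability measure $\hat\pi$ on labellings, such that
\begin{itemize}
\item[$(i)$] $\hat\pi$-almost surely, all the words are good and every block $\sigma$ has danger at most $\delta(\sigma)$;
\item[$(ii)$] $\hat\pi({\cal E})\lesssim\pi({\cal E})$ for every event $\cal E$ which depends only on the labels of a closed subcomplex with at most $q^2$ vertices;
\item[$(iii)$] a given tile carries a given good word $w$ with $\hat\pi$-probability $\approx Q(w)$.
\end{itemize}
\end{proposition}

\preu A bad pattern contains at most $K^6$ readings. By (\ref{marg}) and proposition \ref{rare}, the $\pi$-expectation of the danger of a block $\sigma$ of type $j$ is at most $2K^6\,256^{-j}e^{-t^3/2}\leq\delta_j^4$. Let $B_\sigma$ be the event that this danger exceeds $\delta(\sigma)$. Then $\pi(B_\sigma)\leq\delta(\sigma)^3$.

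Fix a tile $F$. Call a word $w$ {\it good} if, for every choice of positions and every block $\sigma$,
$$\pi(B_\sigma\mid F\hbox{ has the word }w\hbox{ and these positions})\leq\delta(\sigma).$$
This holds automatically for the blocks which do not meet $F$. By the choice of $\Sigma$ and the symmetry of the tiling, the definition does not depend on $F$. For a given $\sigma$, Markov's inequality shows that the labels of $F$ which violate the condition have probability at most $\delta(\sigma)^2$. Using property $(iv)$ of $\pi$ and (\ref{local}), we get
$$\sum_{w\ \rm not\ good}Q(w)\leq2qt\sum_{\sigma\ {\rm meets}\ F}\delta(\sigma)^2\leq e^{-3t^2/2}.$$
Let $B'_F$ be the event that the word of $F$ is not good. It has probability at most $2e^{-3t^2/2}$. By properties $(i)$ to $(iii)$ of $\pi$, conditioning on the label of another tile multiplies this by at most $e^{Ct}$, and the result is less than $\delta_0$.

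We call the events $B_\sigma$ and $B_F'$ {\it forbidden}. We give them the supports of $\sigma$ and $F$, and the {\it costs} $\delta(\sigma)$ and $\delta_0$. We have shown that the probability of a forbidden event is at most its cost, and that this remains true conditionally on any label of any one tile, provided its word is good. By (\ref{local}), the total cost of the forbidden events whose support contains a given vertex is at most $30qe^{-t^2}$.

Lemma \ref{lll} thus applies, two events being neighbours when their supports meet. Let $\cC$ be the event that all forbidden events fail. Then $\hat\pi=\pi(\cdot\mid\cC)$ is well defined and satisfies $(i)$.

For a closed subcomplex $V$, let $\cC_V$ be the event that all forbidden events with support disjoint from $V$ fail. It is independent of the labels of $V$. If $V$ has at most $q^2$ vertices, the last assertion of lemma \ref{lll} gives
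$$\pi(\cC_V)\geq\pi(\cC)\geq(1-60q^3e^{-t^2})\,\pi(\cC_V).$$
For an event $\cal E$ depending on $V$, we obtain $\pi({\cal E}\cap\cC)\leq\pi({\cal E})\pi(\cC_V)\lesssim\pi({\cal E})\pi(\cC)$. This is $(ii)$.

Finally, let $\cal E$ be the event that $F$ has a given good word and given positions. Let $B$ run over the forbidden events whose support $V_B$ meets $F$. Then
\begin{eqnarray*}
\pi({\cal E}\cap\cC)&\geq&\pi({\cal E}\cap\cC_F)-\sum_B\pi({\cal E}\cap B\cap\cC_{F\cup V_B})\\
&\geq&\pi({\cal E})\pi(\cC)\Big(1-2\sum_B\pi(B\mid{\cal E})\Big)\\
&\geq&\pi({\cal E})\pi(\cC)\,(1-60q^2e^{-t^2}).
\end{eqnarray*}
Together with $(ii)$ and (\ref{marg}), this proves $(iii)$.\bull

A labelling is {\it admissible} if it has positive $\hat\pi$-probability.

\subsection{Gluing}

We fix $t$ large, and take an integer $\mathfrak n$ which is very large in terms of $t$ and $\Sigma$. For each admissible labelling, of probability $a$, we take $\lceil\mathfrak na\rceil$ {\it positive} and $\lceil\mathfrak na\rceil$ {\it negative} copies of $\Sigma$ with that labelling. These are our {\it pieces}. A {\it slot} is a tile of a piece.

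Recall that $\Sigma$ has $f$ tiles and $fqn_j$ passages of type $j$. By proposition \ref{admis} and (\ref{marg}), among the pieces of a given sign,
\begin{equation}\label{counts}
\begin{array}{l}
\hbox{the number of slots with a given good word $w$ is }\approx\mathfrak nfQ(w),\\
\hbox{the number of passages with a given reading $r$ is }\lesssim\mathfrak nfJ(r).
\end{array}
\end{equation}

A {\it gluing} is a bijection from the positive slots to the negative slots which preserves words. It defines a bipartite multigraph, whose vertices are the pieces and whose edges are the pairs of matched slots. A {\it bad chain} is a sequence of $k\geq2$ passages in distinct pieces, such that the exit tile of each is matched with the entry tile of the next, and such that their readings are those of a bad pattern.

\begin{proposition}\label{glue}
There is a gluing which has no bad chain, and whose multigraph has no cycle of length at most $K^6$.
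\end{proposition}

\preu Choose the gluing uniformly at random. Each possible short cycle or bad chain defines an event, which says that the gluing contains a given partial matching $A$ with at most $K^6$ pairs. For $\mathfrak n$ large, its probability is at most $2\prod(\mathfrak nfQ(w))^{-1}$, where the product is over the words of these pairs. Two events are neighbours if they have a slot in common.

The second hypothesis of lemma \ref{lll} is a classical fact \cite{es,ls}, whose proof we recall. Let $A'$ be any partial matching of the same positive slots as $A$. Choose a permutation of the negative slots which preserves words, takes $A$ to $A'$, and fixes the slots used by neither. Composing with it sends the gluings which contain $A$ injectively to those which contain $A'$. Every new pair so created has a slot in $A$. Hence, if $\cC$ is the failure of some events which are not neighbours of $A$, then $\Pb(A\cap\cC)\leq\Pb(A'\cap\cC)$. Averaging over $A'$ gives $\Pb(A\cap\cC)\leq\Pb(A)\Pb(\cC)$.

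For the first hypothesis, fix a slot. The number of possible cycles of length $k$ through it is $O(\mathfrak n^{k-1})$, and each has probability $O(\mathfrak n^{-k})$. The contribution of short cycles thus tends to 0 as $\mathfrak n\to\infty$.

If the event of a bad chain involves our slot, then the chain contains a passage $\sigma$ having this slot as entry or exit tile. Fix $\sigma$, a bad pattern, and an index $i$ such that $r_i$ is the reading of $\sigma$. The signs of the pieces alternate. By (\ref{counts}), the possible chains with these data have total probability
$$\lesssim\ 2\prod_{l\neq i}\mathfrak nfJ(r_l)\prod_{0<l<k}\frac1{\mathfrak nfQ(w^l)}=\frac{2\,{\rm wt}}{J(r_i)}.$$
Summing over the pattern and the index gives at most three times the danger of $\sigma$, hence at most $3\delta(\sigma)$. By (\ref{local}), the sum over $\sigma$ is at most $60qe^{-t^2}$. As an event involves at most $2K^6$ slots, lemma \ref{lll} applies.\bull

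\section{Conclusion}\label{conclu}

We now assume that $\G$ is hyperbolic, and prove theorem \ref{crit}.

\subsection{From local to global}

We need the local-to-global principle for quasigeodesics with polynomial constants, so we include the argument.

\begin{lemma}\label{ltg}
Let $K$ be large in terms of $X$. Let $x_0,\ldots,x_\ell$ be points of $X$ such that $d(x_a,x_{a+1})\leq K$, and $d(x_a,x_b)\geq(b-a)/K$ whenever $K\leq b-a\leq K^6$. Then $d(x_0,x_\ell)\geq\ell/2K-2K^6$.
\end{lemma}

\preu Choose $\delta$ such that triangles in the graph $X$ are $\delta$-thin and Gromov products satisfy the four point inequality with constant $\delta$. A geodesic lies within $\delta\log_2l+1$ of any path of length at most $l$ with the same ends, for $l\geq1$ \cite[III.H.1.6]{bh}.

Let $y_i=x_{iK^5}$, so that $d(y_i,y_{i+1})\geq K^4$. Consider the two points at distance $(y_{i-1}|y_{i+1})_{y_i}$ from $y_i$ on geodesics towards $y_{i-1}$ and $y_{i+1}$. They are $\delta$-close. They lie within $2K$ of points $x_a$ and $x_b$ respectively, where $a\leq iK^5\leq b$ and $b-a\leq2K^5$. So $d(x_a,x_b)\leq5K$, which forces $b-a\leq5K^2$. Hence
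$$(y_{i-1}|y_{i+1})_{y_i}\leq d(y_i,x_a)+2K\leq6K^3.$$
It follows by induction that $(y_0|y_{i+1})_{y_i}\leq6K^3+\delta$. Indeed, this inequality for $i-1$ gives $(y_0|y_{i-1})_{y_i}\geq K^4-6K^3-\delta$, and we apply the four point inequality at $y_i$. Therefore $d(y_0,y_{i+1})\geq d(y_0,y_i)+K^4/2$. Since $x_\ell$ is within $K^6$ of the last $y_i$, the lemma follows.\bull

\subsection{The surface}

Take the gluing of proposition \ref{glue}. Remove an open disk from the interior of each slot $F$. Divide the new boundary circle into $qt$ edges, labelled by the letters of the word of $F$. Join each vertex $v$ of $F$ to the point $p(F,v)$ of this circle by an edge, which we label by an identity arrow. Then identify the circles of matched slots, respecting the positions in $\Z/qt$.

We obtain a closed surface with a cell decomposition. It is orientable, since we may reverse the orientation of the negative pieces. Let $S$ be one of its components; it has negative Euler characteristic. The product of the labels around every 2-cell is trivial. Hence the labels define a homomorphism $\pi_1(S)\to\G$, and an equivariant Lipschitz map $\Psi$ from the vertices of the universal cover $\tilde S$ to $X$.

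The circles lift to {\it lines}, which cut $\tilde S$ into lifts of pieces, arranged along a tree. Each lifted piece contains a trivalent tree, whose complementary regions correspond to its boundary lines. Two distinct regions either share one edge, or are joined by a unique shortest path. In both cases this defines a passage from the first to the second, if we allow arbitrary types for a moment.

Let $z$ and $z'$ be vertices lying on lines. We join them by crossing, through these passages, the lifted pieces which separate their lines, and by running along the lines in between. We count as one {\it step} an edge of a line, an edge of a trivalent tree, or a passage of type 0. Let $\ell$ be the number of steps. The combinatorial distance from $z$ to $z'$ is at most $3\ell$. Under $\Psi$, the path gives points $x_0=\Psi(z),x_1,\ldots,x_\ell=\Psi(z')$ with $d(x_a,x_{a+1})\leq t$.

Suppose that $K\leq b-a\leq K^6$. The steps between $a$ and $b$ form a pattern of length $b-a$, because a nonempty part of the path of a passage is again a passage. The entry and exit tiles of a passage are distinct, so the $k$ pieces crossed form a path without backtracking in the multigraph of the gluing. As there is no short cycle, these pieces are distinct. The pattern cannot be bad. For $k\geq2$ it would give a bad chain, and for $k\leq1$ it would give a block of danger at least 1 in an admissible labelling. Thus $d(x_a,x_b)\geq(b-a)/K$.

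By lemma \ref{ltg}, $\Psi$ is a quasi-isometric embedding. So is the homomorphism $\pi_1(S)\to\G$. Its kernel is finite, hence trivial, and its image is a quasiconvex surface subgroup.

\subsection{Finite quotients and end of the proofs}

Let $G=\G/\G'$ be a finite quotient of order $r$, fixed before $t$. In $\Sigma$, choose a tile $F$ and pairwise disjoint tiles $F_1,\ldots,F_r$ adjacent to it. Join each $\partial F_i$ to a base vertex along $\partial F$. This gives loops $\gamma_1,\ldots,\gamma_r$, and each $\gamma_i$ passes exactly once through an edge $e_i$ which no other loop uses.

The chain induced on the finite set $X/\G'$ is irreducible and aperiodic. Hence, under $\pi$, and given the labels of the vertices and of the edges other than the $e_i$, the holonomies of the $\gamma_i$ in $G$ are independent and almost uniform when $t$ is large. With probability at least $r^{-r}/2$, they exhaust $G$. Proposition \ref{admis} $(ii)$, applied to the complementary event, shows that this happens for some admissible labelling. If $S$ is a component containing a piece with that labelling, then $\pi_1(S)$ surjects onto $G$.

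This proves theorem \ref{crit}. Together with proposition \ref{disc}, it gives theorem \ref{main} and corollary \ref{pinch}.\bull

\end{document}
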